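# The Goulden–Jackson–Vakil formula and a compactified Hodge bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2003 Goulden, Jackson and Vakil conjectured an ELSV formula for one-part double Hurwitz numbers on an unknown moduli space of dimension $4g-3+n$. We construct such a space and prove the formula for all $g$ and $n$. The space is a modular compactification of the total space of the Hodge bundle. We also prove that its intersection numbers with one $\lambda$-class are the correlators of the quantum Witten–Kontsevich series. Finally, we decide when a compactified Picard variety, the candidate originally proposed, can satisfy the formula.

## 1. Introduction

We work over $\mathbb C$ with rational Chow groups [Fu, Vi]. Throughout, $n\ge1$ and $2g-2+n>0$.

### 1.1. The problem

Let $\beta_1,\dots,\beta_n$ be positive integers, $d=\sum\beta_i$ and $r=2g-1+n$. The one-part double Hurwitz number $H^g_{(d),\beta}$ counts connected genus $g$ covers of $\mathbb P^1$ with total ramification over $0$, labelled poles of orders $\beta_i$, and $r$ further fixed simple branch points. Covers are weighted by $1/|\mathrm{Aut}|$. By [GJV, Theorem 3.1],

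$$H^g_{(d),\beta}=r!\,d^{\,r-1}\,[x^{2g}]\frac{\prod_i S(\beta_ix)}{S(x)},\qquad S(x)=\frac{\sinh(x/2)}{x/2}.\tag{1.1}$$

By analogy with [ELSV], Goulden, Jackson and Vakil conjectured [GJV, Conjecture 3.5] that

$$H^g_{(d),\beta}=r!\,d\int_{P_{g,n}}\frac{1-\Lambda_2+\Lambda_4-\dots+(-1)^g\Lambda_{2g}}{(1-\beta_1\Psi_1)\cdots(1-\beta_n\Psi_n)}.\tag{1.2}$$

The spaces and classes should be independent of $\beta$ and have the following properties.

- **(a)** $P_{g,n}$ has a (possibly virtual) fundamental class of dimension $4g-3+n$.
- **(b)** There are flat forgetful maps $\pi:P_{g,n+1}\to P_{g,n}$ of relative dimension one, compatible with fundamental classes. They have $n$ sections whose images $\Delta_i$ are Cartier divisors.
- **(c)** The $\Psi_i$ are classes of line bundles that extend the usual cotangent lines from the locus of smooth curves. They satisfy $\Psi_i=\pi^*\Psi_i+\Delta_i$ and $\Psi_i\Delta_i=0$.
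- **(d)** The $\Lambda_{2k}$ are pulled back from $P_{g,1}$ (or $P_{0,3}$), and are the Chern classes of a self-dual vector bundle of rank $2g$.
- **(e)** $P_{g,n}$ contains the universal Picard variety $\mathrm{Pic}_{g,n}$ as an open subset.

They call (e) the most speculative part of the conjecture. Lee and Vakil [LV, §3] stress that "the fundamental question is that of finding the right space".

### 1.2. Previous results

Melo [Me] constructed compactified Picard stacks over $\overline{\mathcal M}_{g,n}$, motivated by this conjecture, and left open whether they carry the required classes.

Several intersection formulas for these Hurwitz numbers are known. Some use orbifold Hodge classes or Chiodo classes [JPT, DL, BDKLM]. Others use the double ramification cycle [BSSZ, CM, CMR], which [BMP] relates to compactified Jacobians. In all of them the space, the cycle or the numerator depends on $\beta$. The closest result is due to Do and Lewański [DL], who note that none of their formulas has all the required properties.

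Shadrin and Zvonkine [SZ] proved that the conjectural $\Psi$-integrals are governed by the KP hierarchy. Blot [Bl] found the coefficients of (1.2) in the quantum Witten–Kontsevich series. The papers [BB, BLS] express all correlators of that series as coefficients of integrals depending on auxiliary ramification data.

### 1.3. Results

In §2 we define a moduli stack $X_{g,n}$ of pointed nodal curves carrying a differential that may take the value $\infty$.

**Theorem A.**

1. $X_{g,n}$ is a normal, irreducible, proper Deligne–Mumford stack of dimension $4g-3+n$. It contains the total space of the Hodge bundle $\mathbb E\to\overline{\mathcal M}_{g,n}$ as a dense open substack. The projection extends to $\rho:X_{g,n}\to\overline{\mathcal M}_{g,n}$.
2. $X_{g,n+1}$ is the universal curve over $X_{g,n}$. The cotangent line classes $\Psi_i$ are nef and satisfy (c).
3. $X_{g,n}$ carries a natural self-dual vector bundle $W$ of rank $2g$. The classes $\Lambda_{2k}:=(-1)^kc_{2k}(W)$ are compatible with pullback by forgetful maps, and $\rho_*\Lambda_{2g}=\lambda_g$.

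**Theorem B.** Formula (1.2) holds on $X_{g,n}$, with its ordinary fundamental class:

$$H^g_{(d),\beta}=r!\,d\int_{X_{g,n}}\frac{c(W)}{\prod_{i=1}^n(1-\beta_i\Psi_i)}.$$

This departs from the wording of the conjecture in two ways. The Hodge bundle replaces the Picard variety in (e). Also, our $\Lambda_{2k}$ differ from Chern classes by the sign $(-1)^k$, so the numerator in (1.2) is the total Chern class of $W$. The proof is geometric and does not use (1.1). It turns the KP theorem of [SZ] into a theorem about actual intersection numbers.

The same space governs the quantum KdV hierarchy. Let $\langle\tau_{b_1}\cdots\tau_{b_n}\rangle_{l,g-l}$ be the quantum Witten–Kontsevich correlators, normalized as in [BLS].

**Theorem C.** For $0\le l\le g$,

$$\langle\tau_{b_1}\cdots\tau_{b_n}\rangle_{l,g-l}=\int_{X_{g,n}}\rho^*\lambda_l\;c(W)\,\Psi_1^{b_1}\cdots\Psi_n^{b_n}.$$

In particular, the correlator vanishes when $\sum b_i<2g-3+n-l$. When $\sum b_i=2g-3+n-l$, it equals $(-1)^g\int_{\overline{\mathcal M}_{g,n}}\lambda_g\lambda_l\prod\psi_i^{b_i}$.

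The last two statements are the minimal level conjecture [BLS, Conjecture 1] for quantum KdV, with the sign $(-1)^g$ that this normalization requires.

The last theorem explains why we give up (e).

**Theorem D.** Consider integral proper Deligne–Mumford compactifications $P_{g,n}$ of $\mathrm{Pic}_{g,n}$, with their ordinary fundamental classes and with classes $\Psi_i$ extending the usual ones.

1. If $g=1$, or if $g\ge2$ and $\Psi_1$ is nef, then (1.2) fails for $n=1$, whatever the $\Lambda_{2k}$ are.
2. If $g\ge2$, there are such compactifications that satisfy (1.2) and (a)–(e) verbatim.

Part 1 excludes $\psi$-classes pulled back from $\overline{\mathcal M}_{g,n}$, such as those of [Me]. The construction in part 2 is not canonical, and it would realize many other polynomials equally well.

### 1.4. The idea

A Hurwitz cover $f$ is a flat section of the connection $\mathrm d-\alpha$, where $\alpha=\mathrm df/f$. The differentials with the same residues as $\alpha$ form a torsor under the Hodge bundle. Inside this torsor, the Hurwitz space is the degeneracy locus of a twisted de Rham complex. The Chern class of that complex gives the integrand of (1.2).

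Counting covers by Segre classes and the branch map is the idea of [ELSV]. Sections of $\mathbb P(\omega\oplus\mathcal O)$ that are finite at the markings occur in Woodward's scaled curves [Wo]. Our stable reduction is related to the multi-scale differentials of [BCGGM].

## 2. The moduli stack

For a prestable $n$-pointed curve $(C,p_1,\dots,p_n)$ of genus $g$, let $\omega$ be the dualizing sheaf and $\omega_{\log}=\omega(\sum p_i)$.

**Definition 2.1.** An *extended differential* on $C$ is a section of the bundle $\mathbb P(\omega\oplus\mathcal O)\to C$. Equivalently, it is a line bundle $T$ with sections

$$\vartheta\in H^0(C,T),\qquad \eta\in H^0(C,\omega\otimes T)$$

that have no common zero. We think of it as $\eta/\vartheta$. It is *stable* if $\deg T=0$, if $\vartheta(p_i)\ne0$ for all $i$, and if

$$A=\omega_{\log}^{\otimes3}\otimes T^{\otimes2}$$

is ample. Let $\mathfrak S_{g,n}$ be the stack of prestable pointed curves with a stable extended differential.

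For an irreducible component $E\subset C$, put $k_E=\deg_E\omega_{\log}$ and $t_E=\deg_ET$. Ampleness means $3k_E+2t_E>0$ for all $E$. There are two kinds of components.

- If $\vartheta|_E=0$, then $E$ is unmarked and $\eta$ trivializes $\omega\otimes T$ on $E$. Hence $t_E=-k_E$.
- Otherwise $t_E\ge0$ is the number of poles of $\eta/\vartheta$ as a section of $\omega|_E$.

**Lemma 2.2.** $\mathfrak S_{g,n}$ is a Deligne–Mumford stack of finite type.

*Proof.* Over the stack of prestable curves, sections of $\mathbb P(\omega\oplus\mathcal O)$ form an open part of a relative Hilbert space. Stability is an open condition. Since $A$ is ample of degree $3(2g-2+n)$, only finitely many dual graphs and multidegrees of $T$ occur. So the stack is algebraic and of finite type.

It remains to show that automorphism groups are finite. A one-parameter group can only move smooth rational components $E$ with $k_E\le0$. On such a component, stability gives $\vartheta|_E\neq0$, and either $k_E=0$ and $t_E\ge1$, or $k_E=-1$ and $t_E\ge2$.

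A meromorphic differential on $\mathbb P^1$ invariant under a one-parameter group is $c\,\mathrm dz/z$ or $c\,\mathrm dz$ in a suitable coordinate. The group fixes the special points, and there is no pole at a marking. This forces $t_E=0$ if $k_E=0$, and $t_E\le1$ if $k_E=-1$. Both contradict stability. ∎

On the open locus where $\vartheta$ has no zero, $T$ is trivial and the pointed curve is stable. This locus is the total space of $\mathbb E$ over $\overline{\mathcal M}_{g,n}$. It is smooth and irreducible of dimension $4g-3+n$, and it contains every object with $C$ smooth.

**Definition 2.3.** $X_{g,n}$ is the normalization of the closure of $\mathbb E$ in $\mathfrak S_{g,n}$. The map $\rho$ stabilizes the underlying pointed curve.

**Proposition 2.4.** The closure of $\mathbb E$ in $\mathfrak S_{g,n}$ is proper. Hence so is $X_{g,n}$.

*Proof.* We use the valuative criteria [DM, §4]. It suffices to test them on discrete valuation rings $R$ whose generic point maps to the dense open locus of smooth curves. So let $\alpha$ be a regular differential on a smooth pointed curve over the fraction field of $R$. We allow finite extensions of $R$. If $\alpha=0$, the assertion is the stable reduction theorem, so assume $\alpha\ne0$.

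A *model* is a prestable pointed curve $\mathcal C/R$ extending the given one. It is a normal surface. Call it *good* if $\alpha$ is regular at the markings and if, near every point, either $\alpha$ is a regular section of $\omega$ or $\alpha^{-1}$ is a regular section of $\omega^{-1}$.

These are exactly the models on which $\alpha$ extends to an extended differential that is finite at the markings. On them $T=\mathcal O(\Theta)$, where $\Theta$ is the polar divisor of $\alpha$. This divisor is vertical, so $\deg T=0$.

*A good model exists.* Mark the zeros of $\alpha$ as well, and take the stable model. Let $\varpi$ be a uniformizer of $R$. Near a node $xy=\varpi^m$, the differential $\alpha$ is a unit times $\varpi^ax^j\,\mathrm dx/x$. Near a marked section $z=0$, it is a unit times $\varpi^az^j\,\mathrm dz/z$ with $j\ge1$.

Thus the order of $\alpha$ along components extends to a function on the metrized dual graph that is affine on each edge and has positive slope on each leg. After a ramified base change, toric blow-ups insert a rational component at each point where this function changes sign.

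In the new model, no node joins a component of positive order to one of negative order. All marked sections, including the zeros, meet components of order $\ge0$. Forgetting the extra markings gives a good model.

*A stable model exists.* Suppose a component $E$ of the special fibre of a good model has $3k_E+2t_E\le0$. Then $k_E\le0$, so $E$ is smooth and rational with at most two special points. It can be contracted to give another model. There are three cases.

- $E\subset\Theta$. Then $E$ is unmarked and $\alpha^{-1}$ is regular near $E$.
- $E\not\subset\Theta$ and $t_E=0$. Then $E\cap\Theta=\emptyset$, so $\alpha$ is regular near $E$.
- $E\not\subset\Theta$ and $(k_E,t_E)=(-1,1)$. Then $E$ is unmarked and $\omega\otimes T$ has degree $0$ on $E$. The section $\eta$ is nonzero at $E\cap\Theta$, so it has no zero on $E$. Hence $\alpha^{-1}$ is regular near $E$.

By normality, the section in question remains regular at the image of $E$. So the contracted model is good. After finitely many contractions it is stable.

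*The stable model is unique.* Let $\mathcal C$ be a stable good model, and let $b:\mathcal C'\to\mathcal C$ be a regular model dominating it. Then $\omega'_{\log}=b^*\omega_{\log}(F)$ with $F$ effective and exceptional.

Let $\Theta'$ be the polar divisor of $\alpha$ as a rational section of $\omega'_{\log}$. On $\mathcal C$ the zeros and poles of $\alpha$ are disjoint, so $\Theta'=\max(b^*\Theta-F,0)$. Therefore

$$(\omega'_{\log})^{\otimes3}(2\Theta')=(b^*A)\bigl(3F-2\min(F,b^*\Theta)\bigr).$$

The divisor on the right is effective and exceptional. Hence $\mathcal C$ is the Proj of the section ring of the left side, which depends only on $\mathcal C'$ and $\alpha$. After base change, any two models are dominated by a common regular model. This proves uniqueness. ∎

This proves Theorem A(1).

## 3. Forgetful maps and tautological classes

We write $\pi$ for every universal curve. Let $L_i=p_i^*\omega$ and $\Psi_i=c_1(L_i)$. On $\mathbb E$ we have $\Psi_i=\rho^*\psi_i$.

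Since $A$ is relatively ample, every line bundle $N$ on the universal curve has a resolution

$$0\to N_1\to N_0\to N\to0,\qquad N_0=\pi^*\pi_*(N\otimes A^m)\otimes A^{-m},\quad m\gg0.\tag{3.1}$$

The $N_j$ are vector bundles with no sections on any fibre, so the $R^1\pi_*N_j$ are vector bundles. In particular $R\pi_*N$ has Chern classes. Define the K-theory class

$$V=R\pi_*(\omega\otimes T)-R\pi_*\mathcal O .$$

**Proposition 3.1.** The universal curve over $X_{g,n}$ is isomorphic to $X_{g,n+1}$. Under this isomorphism $\pi^*V=V$, and for $i\le n$ we have $\Psi_i=\pi^*\Psi_i+\Delta_i$ and $\Psi_i\Delta_i=0$.

*Proof.* Let $S$ be the universal curve. It is proper and irreducible. It is normal, being a generically smooth nodal family over a normal base. Pull the universal family back to $S$. We modify it in two steps, using the diagonal section.

*Step 1.* Apply Knudsen's stabilization $c$ [Kn]. This construction is local and applies to prestable curves. It inserts a rational component wherever the diagonal meets a node or a marking, and it produces a new marking $p_{n+1}$. It satisfies

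$$c^*\bigl(\omega(p_1+\dots+p_n)\bigr)=\omega'(p_1+\dots+p_n),\qquad L_i'=\pi^*L_i(\Delta_i).$$

Pull back $T$, $\vartheta$ and $\eta$. The pullback of $\eta$ has no residues at $p_1,\dots,p_n$. We therefore obtain an extended differential that is finite at those points.

*Step 2.* Let $B\subset S$ be the Cartier divisor where $\vartheta(p_{n+1})=0$. Let $b$ be the blow-up of the family along $p_{n+1}(B)$, with exceptional divisor $F$. Locally the centre is $z=u=0$, where $z$ defines $p_{n+1}$ and $u=\vartheta|_{z=0}$. The result is prestable, and over $B$ the marking $p_{n+1}$ lies on a new rational tail.

We have $\omega''=b^*\omega'(F)$. Put $T''=b^*c^*T(-F)$. Since $\vartheta\equiv u\pmod z$, the section $\vartheta$ defines a section of $T''$ that is nonzero along the new $p_{n+1}$. Also $\omega''\otimes T''=b^*(\omega'\otimes c^*T)$, so $\eta$ pulls back. The two sections still have no common zero.

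*Stability.* In a fibre, Step 1 either raises $k_E$ by one on some component, or creates a component with $(k,t)=(1,0)$. Step 2, when it does anything, lowers $t$ by one on that same component and adds a tail with $(k,t)=(0,1)$. So $3k+2t$ remains positive.

We obtain a birational morphism from $S$ to the closure of $\mathbb E$ in $\mathfrak S_{g,n+1}$.

The types $(-1,1)$ and $(0,0)$ are unstable, so both steps can be recognized from their result. Step 2 was nontrivial exactly when $p_{n+1}$ lies on a component of type $(0,1)$. After undoing it, Step 1 was nontrivial exactly when $p_{n+1}$ lies on a component of type $(1,0)$.

Thus the morphism is injective on geometric points and on automorphism groups. It is proper by Proposition 2.4, hence finite. Since $S$ is normal, $S=X_{g,n+1}$.

Step 2 takes place away from $p_1,\dots,p_n$, so $\Psi_i=\pi^*\Psi_i+\Delta_i$. The normal bundle of $\Delta_i$ is $L_i^{-1}$, so $\Psi_i\Delta_i=0$.

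Finally, $\omega(p_1+\dots+p_n)\otimes T$ pulls back under $cb$ to the corresponding bundle, and $R(cb)_*\mathcal O=\mathcal O$. Since each $(\omega(p_i)\otimes T)|_{p_i}$ is trivial, $\pi^*V=V$. ∎

These identities give $(1-\beta_i\Psi_i)(1+\beta_i\Delta_i)=1-\beta_i\pi^*\Psi_i$. The $\Delta_i$ are disjoint, so every class $\gamma$ on $X_{g,n}$ satisfies the string equation

$$\int_{X_{g,n+1}}\frac{\pi^*\gamma}{\prod_{i\le n}(1-\beta_i\Psi_i)}=d\int_{X_{g,n}}\frac{\gamma}{\prod_{i\le n}(1-\beta_i\Psi_i)}.\tag{3.2}$$

**Lemma 3.2.** $\Psi_i$ is nef.

*Proof.* Take a family over a smooth complete curve. Let $E$ be the component of the geometric generic fibre that contains $p_i$.

If $\eta|_E\ne0$, let $m$ be its order at $p_i$. The leading coefficient of $\eta/\vartheta$ is a nonzero regular section of $L_i^{m+1}$.

If $\eta|_E=0$, then $t_E=0$ and $k_E>0$. So the normalization of $E$ with its special points is stable. After finite base change, normalizing the generic nodes gives a prestable family with this generic fibre. Its stabilization gives a nonzero map from an ordinary cotangent line bundle to $L_i$. Ordinary $\psi$-classes are nef.

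In both cases $\deg L_i\ge0$. ∎

Consider the following complex on the universal curve, in degrees $0$ and $1$:

$$\mathcal K=\bigl[\mathcal O(-p_1)\xrightarrow{\ \eta\ }\omega(p_1)\otimes T\bigr].$$

Define $W=R^1\pi_*\mathcal K$.

**Proposition 3.3.** $W$ is a self-dual vector bundle of rank $2g$, and $c(W)=c(V)$. If $\iota:\overline{\mathcal M}_{g,n}\to\mathbb E\subset X_{g,n}$ is the zero section, then $c_{2g}(W)=(-1)^g\iota_*\lambda_g$.

*Proof.* The Serre dual of $\mathcal K$ is $\mathcal K'=[T^{-1}(-p_1)\xrightarrow{\eta}\omega(p_1)]$. Multiplication by $\vartheta$ gives a map $\mathcal K'\to\mathcal K$. Its cone is the Koszul complex of two sections without common zero, so the map is a quasi-isomorphism. Hence $R\pi_*\mathcal K[1]$ is self-dual.

On each fibre $\mathbb H^0(\mathcal K)\subset H^0(\mathcal O(-p_1))=0$. By duality $\mathbb H^2(\mathcal K)=0$ too. Thus $W$ is a self-dual vector bundle. Its class is $V+2$, which has rank $2g$.

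On each fibre $H^0(\omega(p_1)\otimes T)$ injects into $W$. So $\eta$ defines a section of $W$ that vanishes exactly where $\eta\equiv0$, that is, on the image of $\iota$. Over $\mathbb E$ there is an exact sequence

$$0\to\rho^*\mathbb E\to W\to\rho^*\mathbb E^\vee\to0,$$

and our section is the tautological section of $\rho^*\mathbb E$. The excess intersection formula gives $c_{2g}(W)=\iota_*c_g(\mathbb E^\vee)$. ∎

The odd Chern classes of a self-dual bundle vanish rationally, so $c(W)=\sum_k(-1)^k\Lambda_{2k}$. Theorem A is proved.

**Example.** $X_{1,1}$ is the bundle $\mathbb P(\mathbb E\oplus\mathcal O)$ over $\overline{\mathcal M}_{1,1}$. Along the section at infinity $D_\infty$, the marking lies on a rational tail. So $\Psi_1=\lambda_1+D_\infty$ is the class of the zero section, and $\int\Psi_1^2=\int\Lambda_2=1/24$. Theorem B reads $H^1_{(d),(d)}=d(d^2-1)/12$, in agreement with (1.1).

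## 4. Proof of Theorem B

Fix $\beta$ and write $q=p_{n+1}$.

### 4.1. Introducing residues

Define a stack $\mathfrak S'$ over the affine line with coordinate $s$ in the same way as $\mathfrak S_{g,n+1}$, with one change. Now $\eta$ is a section of $\omega_{\log}\otimes T$, and $\eta/\vartheta$ has residue $-s\beta_i$ at $p_i$ for $i\le n$, and residue $sd$ at $q$.

Étale locally on $\overline{\mathcal M}_{g,n+1}$, choose a section $\xi$ of $\omega_{\log}$ with residues $(-\beta_1,\dots,-\beta_n,d)$. It pulls back under stabilization to a section of $\omega_{\log}$ on prestable curves. The translation

$$\eta\mapsto\eta+s\,\vartheta\,\xi$$

does not change $C$, $T$ or $\vartheta$, and it creates no common zeros. So it identifies $\mathfrak S_{g,n+1}\times\mathbb A^1$ with $\mathfrak S'$, locally over $\overline{\mathcal M}_{g,n+1}$.

Let $\mathcal Y$ be the normalized closure in $\mathfrak S'$ of the locus where $\vartheta$ has no zero. Locally over $\overline{\mathcal M}_{g,n+1}$ it is $X_{g,n+1}\times\mathbb A^1$. Hence it is proper and flat over $\mathbb A^1$, with fibre $X_{g,n+1}$ at $s=0$.

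Let $Y$ be the fibre at $s=1$. It has dimension $4g-2+n$. The locus $Y^\circ\subset Y$ where $\vartheta$ has no zero is dense. It is the $\mathbb E$-torsor over $\overline{\mathcal M}_{g,n+1}$ of logarithmic differentials with the given residues.

The classes $V$, $\Psi_i$ and $\lambda_l$ are defined on $\mathcal Y$. Conservation of number and (3.2) give

$$\int_Y\frac{\lambda_l\,c(V)}{\prod_{i\le n}(1-\beta_i\Psi_i)}=d\int_{X_{g,n}}\frac{\lambda_l\,c(W)}{\prod_{i\le n}(1-\beta_i\Psi_i)}.\tag{4.1}$$

We will use the following property of the curves over $Y$.

$(*)$ *If $\vartheta$ vanishes at a smooth point of a fibre, then it vanishes on the whole component.*

Otherwise the divisor $\{\vartheta=0\}$ would be flat over $Y$ at that point. Its image would then contain a nonempty open set, which contradicts the density of $Y^\circ$.

### 4.2. The twisted de Rham complex

On the universal curve over $Y$ put

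$$M=\mathcal O\Bigl(\sum_{i\le n}\beta_ip_i-dq\Bigr),\qquad M'=M\otimes\omega(q)\otimes T.$$

Define

$$\nabla:M\to M',\qquad \nabla f=\vartheta\,\mathrm df-f\eta .$$

A priori $\nabla f$ lies in $M\otimes\omega_{\log}\otimes T$. Our choice of residues cancels the leading term at every marking, so $\nabla$ does map to $M'$. It is linear over $\mathcal O_Y$.

**Lemma 4.1.** On every fibre $C$, the map $\nabla:H^1(M)\to H^1(M')$ is surjective.

*Proof.* Suppose $\varphi\in H^0(M^{-1}\otimes T^{-1}(-q))=H^1(M')^\vee$ annihilates the image. Put $u=\vartheta\varphi$. For a local section $f$ of $M$,

$$\varphi\,\nabla f+f\,(\mathrm du+\varphi\eta)=\mathrm d(uf).$$

The map $\mathrm d:H^1(\mathcal O)\to H^1(\omega)$ is zero, since exact forms have no residues. By Serre duality, $\mathrm du+\varphi\eta=0$.

Near $q$ this says $\mathrm du=-u\,\eta/\vartheta$. A nonzero solution has a pole of order exactly $d$ at $q$. But $u$ is a section of $\mathcal O((d-1)q-\sum\beta_ip_i)$, so $u$ vanishes near $q$.

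Then $u$ is a regular function on the connected curve $C$, and so $u=0$. Therefore $\vartheta\varphi=\eta\varphi=0$, which gives $\varphi=0$. ∎

**Lemma 4.2.** There is a map of vector bundles $K^0\to K^1$ on $Y$ whose kernel, after any base change, is $\ker(\nabla:\pi_*M\to\pi_*M')$. The class $K^1-K^0$ has rank $2g-1$, and

$$c(K^1-K^0)=\frac{c(V)}{\prod_{i\le n}(1-\beta_i\Psi_i)}.$$

*Proof.* Take resolutions (3.1) of $M$ and $M'$. Let $\mathcal G=M_0\times_{M'}M'_0$ be the fibre product of sheaves of $\pi^{-1}\mathcal O_Y$-modules, formed using $\nabla$. It is an extension of $M_0$ by $M_1'$.

The complex $[M_1\to\mathcal G\to M_0']$ maps quasi-isomorphically onto $[M\to M']$. So the complex of vector bundles

$$R^1\pi_*M_1\to R^1\pi_*\mathcal G\to R^1\pi_*M_0',$$

in degrees $0,1,2$, computes the hypercohomology of $[M\to M']$. This remains true after any base change. Its last map is surjective by Lemma 4.1. Let $K^1$ be the kernel of that map, and let $K^0$ be the first term.

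Filtering by order at the markings, where $T$ is trivial, gives

$$R\pi_*M=R\pi_*\mathcal O+\sum_{i\le n}\sum_{j=1}^{\beta_i}L_i^{-j}-\sum_{j=0}^{d-1}L_{n+1}^{\,j},$$

$$R\pi_*M'=R\pi_*(\omega\otimes T)+\sum_{i\le n}\sum_{j=0}^{\beta_i-1}L_i^{-j}-\sum_{j=1}^{d-1}L_{n+1}^{\,j}.$$

Subtracting, $K^1-K^0=V+(n+1)-\sum_iL_i^{-\beta_i}$. Both assertions follow. ∎

Let $\mathbb P(K^0)\to Y$ be the bundle of lines, and let $\zeta=c_1(\mathcal O(1))$. Let $\mathcal Z\subset\mathbb P(K^0)$ be the zero locus of $\mathcal O(-1)\to K^1$. It is proper. It parametrizes points of $Y$ together with a nonzero $f\in H^0(C,M)$, taken up to scalar, such that $\nabla f=0$.

The localized top Chern class of $K^1(1)$ is a class $[\mathcal Z]^{\mathrm{vir}}$ of dimension $(4g-2+n)-2g=r-1$. For $j\ge0$, the class $\zeta^j\,c_{\mathrm{top}}(K^1(1))$ pushes forward to $c_{2g+j}(K^1-K^0)$ on $Y$. With (4.1) and Lemma 4.2, this gives for $0\le l\le g$

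$$\int_{[\mathcal Z]^{\mathrm{vir}}}\lambda_l\,\zeta^{\,r-1-l}=d\int_{X_{g,n}}\frac{\lambda_l\,c(W)}{\prod_i(1-\beta_i\Psi_i)}.\tag{4.2}$$

### 4.3. The branch morphism

To a point of $\mathcal Z$ with a chosen $f$, we attach a divisor $w=\sum_Ew_E$ on $\mathbb A^1$. The sum runs over the components of $C$. The section $\eta$ of $\omega_{\log}\otimes T$ does not vanish at the markings, since the residues are nonzero.

- If $\eta|_E\ne0$, let $w_E$ be the image under $f$ of the divisor of $\eta$ on the normalization of $E$.
- If $\eta|_E=0$, then $E$ is unmarked, $f$ is constant on $E$, $t_E=0$ and $k_E>0$. Let $w_E=k_E\,[f(E)]$.

In both cases $w_E$ is effective of degree $k_E+t_E$. So $w$ is effective of degree $r$.

The divisor $w$ varies algebraically; compare [FP]. To see this, consider the complex $Q=[\mathcal O\xrightarrow{\eta}\omega_{\log}\otimes T]$ in degrees $-1,0$. It is exact near the markings, and $f$ is a regular function away from them. So $f$ acts on the perfect complex $R\pi_*Q$. The traces $\sigma_j=\operatorname{tr}(f^j)$ are sections of $\mathcal O(j)$ on $\mathcal Z$, and they commute with base change.

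At a geometric point, compare $Q$ with its pullback to the normalization of $C$. The difference consists of two-term complexes $[\mathbb C\to\mathbb C]$ at the nodes, on which the alternating trace is zero. Hence $\sigma_j$ is the $j$-th power sum of $w$. The first $r$ power sums are coordinates on $\mathrm{Sym}^r\mathbb A^1$.

**Lemma 4.3.** Let $C_0$ be the union of the components on which $f$ vanishes identically.

1. On every other component $E$, the section $\vartheta$ has no zero, and $w_E$ is a nonzero divisor that avoids $0$.
2. The multiplicity of $0$ in $w$ is $\deg_{C_0}\omega_{\log}$. It is positive if $C_0\ne\emptyset$.
3. If $C_0=\emptyset$, then the pointed curve is stable and $f$ trivializes $M$.
4. If moreover $w$ is reduced, then $C$ is smooth.

*Proof.* (1) On $E$ we have $\eta=\vartheta\,\mathrm df/f$. Since $\eta$ and $\vartheta$ have no common zero, $\vartheta|_E\ne0$. By $(*)$, the section $\vartheta$ can vanish on $E$ only at nodes of $C$.

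On a branch at a node, $\mathrm df/f$ is a regular section of $\omega$. A zero of $\vartheta$ there would also be a zero of $\eta$. So $\vartheta$ has no zero on $E$. Thus $t_E=0$, and $\deg w_E=k_E>0$ by stability.

At a zero of $f$, the form $\mathrm df/f$ has nonzero residue, so $\eta$ does not vanish there. Hence $w_E$ avoids $0$.

(2) By (1) and $\deg T=0$, we have $\deg_{C_0}T=0$. So the multiplicity of $0$ is $\deg_{C_0}\omega_{\log}=\frac13\deg_{C_0}A$.

(3) By (1), $T$ is trivial, so the pointed curve is stable. The order of $f$ at each smooth point equals the residue of $\eta/\vartheta$ there. The function $f$ cannot vanish at a node, because the residues on both branches would then be positive.

(4) At a node $y$ we have $f(y)\ne0$. So $\eta$ vanishes at $y$, and both branches contribute to the multiplicity of $f(y)$ in $w$. This multiplicity is at least $2$, unless both branches lie on one component on which $f$ is constant. Such a component is unmarked. It therefore meets another component, and that node gives multiplicity at least $2$. ∎

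By (1), $w\ne r[0]$. Hence $(\sigma_1,\dots,\sigma_r)$ defines a morphism to a weighted projective stack,

$$\mathrm{br}:\mathcal Z\to\mathcal P=\bigl[(\mathrm{Sym}^r\mathbb A^1\smallsetminus\{r[0]\})/\mathbb G_m\bigr]=\mathbb P(1,2,\dots,r),$$

with $\mathrm{br}^*\mathcal O(1)=\mathcal O(1)$.

Let $\mathcal P^\circ$ be the locus of divisors that avoid $0$. Let $\mathcal D$ be the stack of stable $(n+1)$-pointed curves with a trivialization $f$ of $M$ up to scalar. Then

$$\mathrm{br}^{-1}(\mathcal P^\circ)\cong\mathcal D\tag{4.3}$$

as stacks. Indeed, by Lemma 4.3 the left side lies over $Y^\circ$, and $f$ trivializes $M$ there. Conversely, over any base, a trivialization $f$ is flat for exactly one differential, namely $\mathrm df/f$.

### 4.4. The count

Choose a reduced divisor $w\in\mathcal P^\circ$ with trivial stabilizer. Its class in $\mathcal P$ is $r!\,c_1(\mathcal O(1))^{r-1}$.

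By (4.3) and Lemma 4.3(4), the part of $\mathcal Z$ over a neighbourhood of $w$ is the classical Hurwitz stack of smooth covers, modulo scaling. It is étale over $\mathcal P$, of degree $H^g_{(d),\beta}$.

There $\mathcal Z$ is smooth of the expected dimension $r-1$ inside the smooth stack $\mathbb P(K^0)|_{Y^\circ}$. So its virtual class is its fundamental class. Therefore

$$H^g_{(d),\beta}=r!\int_{[\mathcal Z]^{\mathrm{vir}}}\zeta^{\,r-1}.$$

Together with (4.2) for $l=0$, this proves Theorem B. ∎

## 5. Proof of Theorem C

Let $\mathcal R$ be the space of genus $g$ rubber stable maps to $\mathbb P^1$ with profile $(d)$ over $0$ and $\beta$ over $\infty$ [GV]. Its virtual dimension is $r-1$. Let $\tilde\psi$ be the cotangent class of the target at $\infty$.

We use [BLS, Theorem 1] for the trivial cohomological field theory, with $0$ and $\infty$ interchanged. It states that

$$\sum_{b_1,\dots,b_n}\langle\tau_{b_1}\cdots\tau_{b_n}\rangle_{l,g-l}\prod_i\beta_i^{b_i}=\frac1d\int_{[\mathcal R]^{\mathrm{vir}}}\lambda_l\,\tilde\psi^{\,r-1-l}.$$

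By (4.2), it suffices to prove

$$\int_{[\mathcal R]^{\mathrm{vir}}}\lambda_l\,\tilde\psi^{\,r-1-l}=\int_{[\mathcal Z]^{\mathrm{vir}}}\lambda_l\,\zeta^{\,r-1-l}.\tag{5.1}$$

Collapse the target chain of a rubber map onto its component containing $\infty$. This gives a function $f$ on the source, up to scalar, and a branch divisor $w$ of degree $r$ on $\mathbb A^1$. The components on which $f$ is nonconstant contribute to $w$ as in §4.3. The others contribute $k_E[f(E)]$.

We obtain a map $\mathcal R\to\mathcal P$. It is the branch map to the Losev–Manin space modulo $S_r$, followed by the contraction defined by the cotangent line at $\infty$. So $\mathcal O(1)$ pulls back to $\tilde\psi$. The preimage of $\mathcal P^\circ$ is the locus with irreducible target, which is again $\mathcal D$.

**Step 1. The two virtual classes agree on $\mathcal D$.** The stack $\mathcal D$ is locally closed in $\overline{\mathcal M}=\overline{\mathcal M}_{g,n+1}$. Siebert's formula [Si] says that the virtual class is the part of $c(T^{\mathrm{vir}})^{-1}\cap c_F(\mathcal D)$ of the expected dimension, where $c_F$ is Fulton's canonical class. So it is enough to compare the virtual tangent bundles in K-theory.

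For $\mathcal R$, the logarithmic tangent bundle of $(\mathbb P^1,0,\infty)$ is trivial. Hence

$$T^{\mathrm{vir}}=T_{\overline{\mathcal M}}+R\pi_*\mathcal O-1=T_{\overline{\mathcal M}}-\mathbb E^\vee .$$

For $\mathcal Z$, the bundles $M\otimes\mathcal O(1)$ and $T$ are trivial over $\mathcal D$. So $(K^0-K^1)(1)=R\pi_*\mathcal O-R\pi_*\omega(q)=1-\mathbb E^\vee-\mathbb E$, and

$$T^{\mathrm{vir}}=T_{\overline{\mathcal M}}+\mathbb E+(K^0-K^1)(1)-1=T_{\overline{\mathcal M}}-\mathbb E^\vee .$$

The two agree.

Map $\mathcal Z$ and $\mathcal R$ to the coarse space of $\overline{\mathcal M}\times\mathcal P$, and push both virtual classes to the union of the two images. By excision, their difference is a combination of $(r-1)$-dimensional subvarieties $\Sigma$ contained in the images of $\mathcal Z\smallsetminus\mathcal D$ and $\mathcal R\smallsetminus\mathcal D$. It remains to show that $\lambda_l\zeta^{r-1-l}$ has degree zero on each such $\Sigma$.

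**Step 2. An inequality.** Take a point of $\mathcal Z\smallsetminus\mathcal D$ or $\mathcal R\smallsetminus\mathcal D$. For $a\in\mathbb A^1$, let $\mu_a$ be the multiplicity of $a$ in $w$. Let $h_a$ be the sum of the geometric genera of the components on which $f\equiv a$. We claim that

$$\mu_a\ge2h_a .$$

Let $C'$ be a connected component of the union of those components. Let $g'$ be its arithmetic genus, and let $m\ge1$ be its number of markings and attaching nodes.

If $a\ne0$, then $C'$ is unmarked and contributes $2g'-2+m$ to $\mu_a$. Each of the $m$ opposite branches contributes at least $1$. The total is at least $2g'$.

If $a=0$, then $\mu_0=\sum_{C'}(2g'-2+m)$, so it suffices to show $m\ge2$. For $\mathcal R$, the curve $C'$ contains $q$ and an attaching node.

For $\mathcal Z$, suppose that $C'$ is unmarked and has a single attaching node. On the opposite branch, $f$ vanishes at the node and $\vartheta$ does not. So $\eta/\vartheta$ has nonzero residue there. On nearby smooth curves over $Y$, however, the vanishing cycle bounds a subsurface without poles. Its period is zero, and by continuity so is the residue. This contradiction proves the claim.

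It follows that $\mu_a\ge h_a+1$ for every $a$ in the support of $w$. This support contains $0$. Let $s$ be its number of nonzero points, and let $h=\sum h_a$. Then

$$r\ge h+s+1.\tag{5.2}$$

**Step 3. Vanishing.** We follow an idea of Looijenga [Lo]. Replace $\Sigma$ by a generically finite projective cover that maps to $\mathcal Z$ or $\mathcal R$. We may also assume that its map to $\overline{\mathcal M}$ lifts to the product $\prod_v\overline{\mathcal M}_{g_v,n_v}$ associated with its generic dual graph. Then $c(\mathbb E)=\prod_vc(\mathbb E_v)$. Take $h$ and $s$ at the generic point of $\Sigma$.

The image of $\Sigma$ in $\mathcal P$ has dimension at most $s-1$. A normalized component on which $f$ is nonconstant is a cover of degree at most $d$, branched only over $0$, $\infty$ and $w$. By the Riemann existence theorem, $w$ determines it up to finitely many choices.

The $\lambda$-classes of such a component are pulled back from the coarse space of $\overline{\mathcal M}_{g_v}$, or of $\overline{\mathcal M}_{1,1}$ if $g_v=1$. So $\zeta$ and all these $\lambda$-classes are pulled back from a single variety of dimension at most $s-1$.

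The remaining factors of $c(\mathbb E)$ form the Chern class of a bundle of rank $h$. By (5.2), $(s-1)+h<r-1$. Hence $\lambda_l\zeta^{r-1-l}$ vanishes on $\Sigma$.

This proves (5.1), and with it the formula in Theorem C. The last two statements of the theorem follow from Proposition 3.3 and $\iota^*\Psi_i=\psi_i$. ∎

## 6. Proof of Theorem D

### 6.1. The obstruction

By (1.1), formula (1.2) forces

$$\int_{P_{g,1}}\Psi_1^{4g-2}=\frac1{4^g(2g+1)!}>0 .$$

Pull back to a smooth projective variety $S$ that is generically finite over $P_{g,1}$. Through a general point of $S$ passes a complete curve lying over a single Jacobian. The class $\Psi_1$ has degree zero on it, so $\Psi_1$ is not big. If $\Psi_1$ is nef, its top power is therefore zero, a contradiction.

If $g=1$, then $S$ is a surface. The preimage $F$ of a general Jacobian is a nonzero effective divisor with $F^2=\Psi_1\cdot F=0$. The Hodge index theorem gives $\Psi_1^2\le0$, again a contradiction. This proves part 1.

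The surface $\overline{\mathcal M}_{1,2}$ compactifies $\mathrm{Pic}_{1,1}$ and has $\int\psi_1^2=1/24$, in agreement with the genus one case of [GJV]. But this $\psi_1$ has degree one on the Jacobians, so it does not extend the class pulled back from $\mathcal M_{1,1}$.

### 6.2. The verbatim statement for $g\ge2$

Put $m=4g-3$, which is odd and at least $5$. Let $B\to\overline{\mathcal M}_g$ be the rigidified compactified Picard stack of degree $g$. It is a smooth, irreducible, proper Deligne–Mumford stack of dimension $m$ [Ca, KP]. The degree is immaterial once there is a marking.

We will modify $B$ and the family of stable curves over it, above finitely many boundary points with trivial automorphism group. This will give a smooth proper stack $B'$, a prestable family $\mathcal C\to B'$, and a self-dual bundle $W'$ of rank $2g$.

Put $P_{g,1}=\mathcal C$, and let $P_{g,n+1}$ be the universal curve over $P_{g,n}$ obtained by Knudsen's construction. Let $\Psi_i$ be the cotangent classes, and let $\Lambda_{2k}=c_{2k}(W')$. Properties (a)–(e) then hold.

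The numbers $\int\Lambda_{2k}\prod\Psi_i^{b_i}$ are symmetric and satisfy the string and dilaton equations. So do the values that (1.2) prescribes for them [GJV, Proposition 3.10]. It is therefore enough to match those with all $b_i\ge2$.

Put $\kappa_j=\pi_*c_1(\omega_{\mathcal C/B'})^{j+1}$. By the usual triangular relation between $\psi$- and $\kappa$-integrals, it suffices to show that the numbers

$$I_{k,\mu}=\int_{B'}c_{2k}(W')\prod_j\kappa_{\mu_j},\qquad 0\le k\le g,\quad \mu\vdash m-2k,$$

can be given arbitrary rational values.

*Modifying the base.* Blow up one of the chosen points. The exceptional divisor has top self-intersection $1$. If we also blow up a line in it, the new exceptional divisor has top self-intersection $-(m-3)$. This is because $m$ is odd and the normal bundle of the line has degree $m-3$.

Make one or both of these blow-ups, and take the $N$-th root stack along the last exceptional divisor. We get an effective Cartier divisor $G$ over the chosen point with

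$$G^m=N^{-m}\qquad\text{or}\qquad G^m=-(m-3)N^{-m}.$$

Every rational number is a finite sum of such values.

*Modifying the curve.* Choose positive integers $a_1,\dots,a_m$. Choose also $m$ disjoint sections of the smooth locus over the formal neighbourhood of the point. For each $i$, blow up the part of the $i$-th section that lies over the divisor $a_iG$. The family remains prestable.

The centre has normal bundle $\mathcal O\oplus\mathcal O(a_iG)$. So its exceptional divisor $F_i$ satisfies $\pi_*F_i^{j+1}=-(a_iG)^j$ for $j\ge1$. The old dualizing sheaf is trivial on $F_i$. Therefore $\kappa_j$ changes by $-\mathsf p_j(a)G^j$, where $\mathsf p_j$ is the $j$-th power sum.

*The bundle.* At each chosen point, pick integers $y_1,\dots,y_g$. Let $N_j=\mathcal O(\sum y_jG)$, where the sum runs over the chosen points. Put $W'=\bigoplus_{j=1}^g(N_j\oplus N_j^{-1})$.

Divisors $G$ over different points are disjoint. Classes of positive degree pulled back from $B$ vanish on them. Monomials of degree $m$ in the old $\kappa$-classes vanish, since $m>\dim\overline{\mathcal M}_g$. Hence

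$$I_{k,\mu}=(-1)^{k+\ell(\mu)}\sum_{\text{chosen points}}G^m\;e_k(y_1^2,\dots,y_g^2)\,\mathsf p_\mu(a_1,\dots,a_m),$$

where $e_k$ is the elementary symmetric polynomial.

The polynomials $e_k\,\mathsf p_\mu$ are linearly independent. So their vectors of values at positive integer points span the whole space of rational vectors $(I_{k,\mu})$. By using the same $(a,y)$ at several points, we can give each such vector any rational coefficient. Thus every rational vector occurs, which proves part 2. ∎

## References

- [BB] X. Blot, A. Buryak, *Quantum intersection numbers and the Gromov–Witten invariants of $\mathbb{CP}^1$*, arXiv:2402.16464.
- [BCGGM] M. Bainbridge, D. Chen, Q. Gendron, S. Grushevsky, M. Möller, *The moduli space of multi-scale differentials*, arXiv:1910.13492.
- [BDKLM] G. Borot, N. Do, M. Karev, D. Lewański, E. Moskovsky, *Double Hurwitz numbers: polynomiality, topological recursion and intersection theory*, Math. Ann. 387 (2023).
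- [Bl] X. Blot, *The quantum Witten–Kontsevich series and one-part double Hurwitz numbers*, Geom. Topol. 26 (2022).
- [BLS] X. Blot, D. Lewański, S. Shadrin, *Cohomological representations of quantum tau functions*, arXiv:2411.03499.
- [BMP] Y. Bae, S. Molcho, A. Pixton, *Fourier transforms and Abel–Jacobi theory*, arXiv:2506.06116.
- [BSSZ] A. Buryak, S. Shadrin, L. Spitz, D. Zvonkine, *Integrals of ψ-classes over double ramification cycles*, Amer. J. Math. 137 (2015).
- [Ca] L. Caporaso, *A compactification of the universal Picard variety over the moduli space of stable curves*, J. Amer. Math. Soc. 7 (1994).
- [CM] R. Cavalieri, S. Marcus, *A geometric perspective on the piecewise polynomiality of double Hurwitz numbers*, arXiv:1310.4040.
- [CMR] R. Cavalieri, H. Markwig, D. Ranganathan, *Pluricanonical cycles and tropical covers*, Trans. Amer. Math. Soc. 378 (2025).
- [DL] N. Do, D. Lewański, *On the Goulden–Jackson–Vakil conjecture for double Hurwitz numbers*, arXiv:2003.08043.
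- [DM] P. Deligne, D. Mumford, *The irreducibility of the space of curves of given genus*, Publ. Math. IHÉS 36 (1969).
- [ELSV] T. Ekedahl, S. Lando, M. Shapiro, A. Vainshtein, *Hurwitz numbers and intersections on moduli spaces of curves*, Invent. Math. 146 (2001).
- [FP] B. Fantechi, R. Pandharipande, *Stable maps and branch divisors*, Compositio Math. 130 (2002).
- [Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.
- [GJV] I. P. Goulden, D. M. Jackson, R. Vakil, *Towards the geometry of double Hurwitz numbers*, Adv. Math. 198 (2005), arXiv:math/0309440.
- [GV] T. Graber, R. Vakil, *Relative virtual localization and vanishing of tautological classes on moduli spaces of curves*, Duke Math. J. 130 (2005).
- [JPT] P. Johnson, R. Pandharipande, H.-H. Tseng, *Abelian Hurwitz–Hodge integrals*, Michigan Math. J. 60 (2011).
- [Kn] F. Knudsen, *The projectivity of the moduli space of stable curves II*, Math. Scand. 52 (1983).
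- [KP] J. Kass, N. Pagani, *The stability space of compactified universal Jacobians*, Trans. Amer. Math. Soc. 372 (2019).
- [Lo] E. Looijenga, *On the tautological ring of $\mathcal M_g$*, Invent. Math. 121 (1995).
- [LV] Y.-P. Lee, R. Vakil, *Algebraic structures on the topology of moduli spaces of curves and maps*, arXiv:0809.1879.
- [Me] M. Melo, *Compactified Picard stacks over the moduli stack of stable curves with marked points*, Adv. Math. 226 (2011).
- [Si] B. Siebert, *Virtual fundamental classes, global normal cones and Fulton's canonical classes*, in: Frobenius Manifolds, Vieweg, 2004.
- [SZ] S. Shadrin, D. Zvonkine, *Changes of variables in ELSV-type formulas*, arXiv:math/0602457.
- [Vi] A. Vistoli, *Intersection theory on algebraic stacks and on their moduli spaces*, Invent. Math. 97 (1989).
- [Wo] C. Woodward, *Quantum Kirwan morphism and Gromov–Witten invariants of quotients I*, Transform. Groups 20 (2015).
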